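# The Harris–Viehmann conjecture without Hodge–Newton reducibility

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Harris–Viehmann conjecture for all local Shimura data over a $p$-adic field. We deduce it from a parabolic induction formula for spaces of local shtukas between two arbitrary bundles, for arbitrary cocharacters, with $\overline{\mathbb Q}_\ell$ or $\overline{\mathbb F}_\ell$ coefficients. Without Hodge–Newton reducibility these spaces have strata that are not parabolically induced. We show that their contribution cancels, by identifying Frobenius with the action of a central element.

## 1. Introduction

Let $E/\mathbb Q_p$ be finite, with uniformizer $\varpi$ and residue field $\mathbb F_q$. Put $k=\overline{\mathbb F}_q$. Fix a prime $\ell\ne p$ and $\sqrt q\in\overline{\mathbb Z}_\ell$. Let $G$ be a connected reductive group over $E$. An element $b\in G(\breve E)$ has a Newton cocharacter $\nu_b$, a $\sigma$-centralizer $G_b$, and an associated $G$-bundle $\mathcal E_b$ on the Fargues–Fontaine curve. We use the convention $\mathcal E_\varpi=\mathcal O(-1)$, so the slopes of $\mathcal E_b$ are the negatives of the weights of $\nu_b$.

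Let $(G,b,\mu)$ be a local Shimura datum, so $\mu$ is minuscule and $[b]\in B(G,\mu)$. Let $F$ be its reflex field. The local Shimura variety $\mathrm{Sht}_{G,b,\mu,K}$ parametrizes modifications in which $\mathcal E_b$ has position $\mu$ relative to the trivial bundle, at level $K\subset G(E)$. Let $d_\mu$ be its dimension. For an admissible $\overline{\mathbb Q}_\ell$-representation $\rho$ of $G_b(E)$, put

$$\mathrm{Mant}_{G,b,\mu}(\rho)=\sum_{i,j}(-1)^{i+j}\varinjlim_K \mathrm{Ext}^j_{G_b(E)}\big(H^i_c(\mathrm{Sht}_{G,b,\mu,K,\mathbb C_p},\overline{\mathbb Q}_\ell),\rho\big)(-d_\mu).$$

This virtual representation of $G(E)\times W_F$ is written $H^\bullet(\mathrm{RZ}^\infty_{G,b})_\rho$ in [Ho]. The Harris–Viehmann conjecture [RV, §8] expresses it by parabolic induction when $b$ is not basic. Bertoloni Meli [BM, Conjecture 3.2.1] corrected the statement by a Tate twist.

### Previous results

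Following Boyer [Bo], the conjecture was proved for *Hodge–Newton reducible* data:

- by Mantovan [Ma] and Shen [Sh] for EL and PEL type;
- by Hong [Ho] for unramified Hodge type;
- by Hansen [Han1] for $\mathrm{GL}_n$;
- by Nair–Zhou [NZ] for a class of unramified data of abelian type;
- by Hamann–Imai [HI], building on Gaisin–Imai [GI], for general quasi-split groups.

Without that hypothesis, Nguyen [Ng] proved cases for $\mathrm{GL}_n$ under restrictions on the $L$-parameter of $\rho$. Hansen–Kaletha–Weinstein [HKW] study the elliptic part of the character of $\mathrm{Mant}$, without the Weil action.

Work on the general case has been announced. The paper [BM] refers to forthcoming work of Scholze, and [HHS, §1.4] announces a sequel with applications to local Shimura varieties; see also [CHZ]. To my knowledge these have not appeared, and nothing below depends on them.

### New results

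Let $P=MU$ be a parabolic subgroup of $G$, and put $\mathfrak u=\mathrm{Lie}\,U$. We write $\mathrm{Ind}$ for unnormalized induction.

**Theorem A.** *Let $(G,b,\mu)$ be any local Shimura datum with $b\in M(\breve E)$ and $M_b=G_b$. Let $I$ be the set of $M$-conjugacy classes of cocharacters $\lambda$ in the class $\mu$ such that $[b]_M\in B(M,\lambda)$. Let $F_\lambda$ be the reflex field of $\lambda$, and let $a(\lambda)$ be the multiplicity of the weight $1$ of $\lambda$ on $\mathfrak u$. Let $\varepsilon$ be the character $|\det|$ of $M_b(E)$ on the sum of the positive weight spaces of $\nu_b$ in $\mathfrak u_{\breve E}$. Then for every admissible $\rho$,*

$$\mathrm{Mant}_{G,b,\mu}(\rho)=\sum_{\lambda\in I/W_F}\mathrm{Ind}_{W_{F_\lambda}}^{W_F}\,\mathrm{Ind}_{P(E)}^{G(E)}\,\mathrm{Mant}_{M,b,\lambda}(\rho\otimes\varepsilon)\,(-a(\lambda)).$$

The parabolic in the conjecture is the one adapted to the Harder–Narasimhan filtration of $\mathcal E_b$, as in [HI]. In our convention $\nu_b$ then has negative weights on $\mathfrak u$, so $\varepsilon=1$, and Theorem A is the corrected conjecture. In the Hodge–Newton reducible case $I$ has one element and $a(\lambda)=0$, which gives Hong's theorem.

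For example, take $G=\mathrm{GL}_5$, $\mu=(1,1,0,0,0)$, and $b$ with slopes $1/3$ and $1/2$. This datum is not Hodge–Newton reducible. The theorem says that $\mathrm{Mant}$ is induced from the Lubin–Tate towers of heights $3$ and $2$, with Tate twist $(-1)$.

Theorem A follows from a more general formula. Let $F/E$ be any finite extension. Let $V$ be a representation of $\widehat G\rtimes W_F$ on a finite free $\mathbb Z_\ell[\sqrt q]$-module, with $W_F$ acting through a finite quotient. Let $T_V$ be the Hecke operator of [FS]. For $b,b'\in B(G)$, put

$$\mathcal H^{G,V}_{b,b'}=j_{b'}^*\,T_V\,j_b .$$

Here $j_b$ and $j_b^*$ are the normalized extension by zero from, and restriction to, the stratum $\mathrm{Bun}_G^b$ (§2.2). The kernel of this functor is, up to normalization, the cohomology of the space of shtukas between $\mathcal E_b$ and $\mathcal E_{b'}$.

If $c\in B(M)$ maps to $b\in B(G)$, then $P_c$ is a parabolic subgroup of $G_b$ with Levi $M_c$. Write $\mathrm{nInd}_c$ for the corresponding normalized induction.

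**Theorem B.** *Let $c\in B(M)$ have image $b\in B(G)$, and let $b'\in B(G)$ be arbitrary. Let $\tau$ be a smooth representation of $M_c(E)$ of finite length over $\overline{\mathbb Q}_\ell$ or $\overline{\mathbb F}_\ell$. Then, as virtual representations of $G_{b'}(E)\times W_F$,*

$$\big[\mathcal H^{G,V}_{b,b'}(\mathrm{nInd}_c\,\tau)\big]=\sum_{c'\in B(M),\ c'\mapsto b'}\big[\mathrm{nInd}_{c'}\,\mathcal H^{M,V|_{\widehat M}}_{c,c'}(\tau)\big].\tag{B}$$

This goes beyond the conjecture. The representation $V$ need not be minuscule, $b'$ need not be basic, and the coefficients may be modular. Also $M_c$ may be a proper Levi subgroup of $G_b$, so the formula has content for basic $b$.

### Method

We compute the Hecke translate of a geometric Eisenstein series in two ways. The filtration in §3 adapts a familiar argument of [BG] and [FS, §IX.7], and presumably overlaps with the announced sequel to [HHS].

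The main step is Theorem 5.4: non-split $P$-bundles contribute zero to Eisenstein series in the Grothendieck group. For Borel subgroups and suitably generic characters, related vanishing is proved in [Ham]; see [Han2] for related expectations. Our proof uses the relation between Frobenius and $\nu_b(\varpi)$ that underlies the Weil descent results of [RZ, Ch. 3]. The passage to non-integral representations follows the idea of [HKW, §6.5].

## 2. Conventions and quoted results

Unless stated otherwise, $\Lambda$ is a $\mathbb Z_\ell[\sqrt q]$-algebra killed by a power of $\ell$. We write $D(Z)=D_{\text{ét}}(Z,\Lambda)$, with the formalism of [Sch], and all functors are derived. Put $*=\mathrm{Spd}\,k$ and $\langle x\rangle=(x)[2x]$ for $x\in\frac12\mathbb Z$. Automorphism groups act on stalks by transport of structure.

A complex of smooth representations is *admissible* if its invariants under every open pro-$p$ subgroup are perfect over $\Lambda$.

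### 2.1. Strata

We use the following facts from [FS, III.5, V.1.1, V.2.2, V.2.3, V.7.1].

The stratum $i_b:\mathrm{Bun}_G^b\to\mathrm{Bun}_G$ is the classifying stack of $\widetilde G_b=\widetilde G_b^{>0}\rtimes G_b(E)$. The group $\widetilde G_b^{>0}$ is a successive extension of the Banach–Colmez spaces of the isoclinic pieces of $\mathfrak g_b^+$, the positive slope part of the adjoint bundle. Pullback along $s_b:[*/G_b(E)]\to\mathrm{Bun}_G^b$ is an equivalence $D(\mathrm{Bun}_G^b)\simeq D(G_b(E),\Lambda)$.

We have $D(*)=D(\Lambda)$, and $D(\mathrm{Bun}_G)=D(\mathrm{Bun}_G\times\mathrm{Spd}\,C)$ for algebraically closed perfectoid fields $C$. An object $A\in D(\mathrm{Bun}_G)$ is universally locally acyclic (ULA) if and only if every $s_b^*i_b^*A$ is admissible.

### 2.2. Normalizations

On $\mathrm{Pic}=\coprod_{d\in\mathbb Z}[*/E^\times]$, consider the invertible complex equal to $|\cdot|^{1/2}[-d]$ on the component of degree $d$. For a family of vector bundles $\mathcal V$, let $e(\mathcal V)^{1/2}$ be its pullback along $\det\mathcal V$, and let $e(\mathcal V)$ be its square. This construction is multiplicative in exact sequences and takes duals to inverses.

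If $\mathcal V$ comes from an isocrystal and has positive slopes, then by [HI, §2],

$$R\Gamma_c(\mathrm{BC}(\mathcal V),\Lambda)=|\det|\,[-2\deg\mathcal V]=e(\mathcal V),\tag{2.1}$$

equivariantly for automorphisms of the isocrystal.

For the universal divisor $D$ over $\mathrm{Div}^1$ we have

$$e(\mathcal O(D))^{1/2}\simeq\Lambda\langle-1/2\rangle.\tag{2.2}$$

Indeed, by Lubin–Tate theory [FS, §II.2], the $\mathbb Z$-torsor obtained from the $E^\times$-torsor $\mathrm{Isom}(\mathcal O(1),\mathcal O(D))$ is $\mathrm{Spd}\,\breve E\to\mathrm{Div}^1$. So the left side is $\Lambda(\pm1/2)[-1]$, with a sign independent of $\Lambda$. Applying (2.1) to

$$0\to\mathrm{BC}(\mathcal O(1))\to\mathrm{BC}(\mathcal O(1)(D))\to\mathbb A^1\to0$$

gives $e(\mathcal O(D))=\Lambda\langle-1\rangle$. Taking $\Lambda$ in which $q^2\ne1$ determines the sign.

Put $e_b=e(\mathfrak g_b^+)$, and define

$$j_b\tau=i_{b!}(s_b^*)^{-1}(\tau\otimes e_b^{1/2}),\qquad j_b^*A=s_b^*i_b^*A\otimes e_b^{-1/2}.$$

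The fibre of $s_b$ is $\widetilde G_b^{>0}$. So (2.1) and the projection formula give

$$s_b^*s_{b!}\tau=\tau\otimes e_b,\qquad i_{b!}s_{b!}\tau=j_b(\tau\otimes e_b^{1/2}).\tag{2.3}$$

### 2.3. Hecke operators

Let $J$ be a finite set and $\mathcal B$ a small v-stack over $(\mathrm{Div}^1)^J$. For $H\in\{G,P,M\}$, the stack $\mathrm{Hck}_H$ over $\mathcal B$ classifies $H$-bundles $\mathcal E_1,\mathcal E_2$ with a modification at the legs. It has projections $h_1$ to $\mathrm{Bun}_H$ and $h_2$ to $\mathrm{Bun}_H\times\mathcal B$. The position of $\mathcal E_1$ relative to $\mathcal E_2$ gives a map to $[L^+H\backslash\mathrm{Gr}_H]$.

For a complex $S$ with bounded support on $[L^+G\backslash\mathrm{Gr}_G]$, put

$$T_SA=h_{2!}(h_1^*A\otimes S).$$

When $S$ is the Satake sheaf of $V$, this is $T_V$. These operators preserve ULA objects and carry an action of the Weil group for each leg [FS, §IX.2]. They preserve the property of being supported on finitely many strata, since $h_1$ is proper on the support of $S$.

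### 2.4. Eisenstein series

Consider $\mathrm{Bun}_M\xleftarrow{\mathrm{pr}_M}\mathrm{Bun}_P\xrightarrow{\mathrm{pr}_G}\mathrm{Bun}_G$. Let $\Omega=e(\mathfrak u_{\mathcal E})^{1/2}$, where $\mathfrak u_{\mathcal E}$ is the vector bundle attached to $\mathfrak u$ and the universal $M$-bundle. Put

$$\mathrm{Eis}(A)=\mathrm{pr}_{G!}\,\mathrm{pr}_M^*(\Omega\otimes A).$$

This functor commutes with colimits and with change of coefficients. We use two results of [HHS, §1.2].

- **(E1)** The map $\mathrm{pr}_G$ is partially proper and representable in locally spatial diamonds. On each connected component of $\mathrm{Bun}_P$, its geometric fibres have finite $\dim.\mathrm{trg}$.
- **(E2)** If $A$ is ULA and supported on finitely many connected components, then $\mathrm{Eis}(A)$ is ULA.

### 2.5. Parameters

Let $L$ be an algebraically closed field of characteristic $\ell$, and let $H/E$ be reductive. Irreducible smooth $L$-representations of $H(E)$ are admissible, and finitely generated admissible ones have finite length [Vi, II.2.8, II.5.10].

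Each irreducible $\pi$ has a semisimple parameter $\varphi_\pi$, determined by the scalars through which the excursion operators act. We use the following facts from [FS, §IX.6 and Theorem IX.7.2].

- **(P1)** The parameter $\varphi_\pi$ is compatible with central characters and with twists by characters of torus quotients of $H$.
- **(P2)** Let $\pi$ be an irreducible representation of $H_b(E)$. The excursion operators of $H$ act on $j_b\pi$ through the composite of $\varphi_\pi$ with an embedding ${}^LH_b\to{}^LH$. This is the Levi embedding, up to an unramified twist given by a cocharacter evaluated at $\sqrt q$.

## 3. Hecke operators on Eisenstein series

On $\mathrm{Hck}_M$, the line bundle $\mathcal D=\det\mathfrak u_{\mathcal E_1}\otimes(\det\mathfrak u_{\mathcal E_2})^{-1}$ is trivialized away from the legs. It depends only on the point of $[L^+M\backslash\mathrm{Gr}_M]$. Put $n=-\deg\mathcal D$, a locally constant function. We have

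$$h_1^*\Omega\simeq h_2^*\Omega\otimes e(\mathcal D)^{1/2}.\tag{3.1}$$

For one leg, $e(\mathcal D)^{1/2}=\Lambda\langle n/2\rangle$ by (2.2).

Let $r:\mathrm{Gr}_P\to\mathrm{Gr}_M$ be the projection, and put

$$S_M=e(\mathcal D)^{1/2}\otimes r_!(S|_{\mathrm{Gr}_P})=\bigoplus_nS_n,$$

decomposed according to the value of $n$. This complex is $L^+P$-equivariant. It descends to $[L^+M\backslash\mathrm{Gr}_M]$, since $L^+U$ is pro-unipotent and acts trivially on $\mathrm{Gr}_M$ [FS, VI.4.1].

The functor $S\mapsto S_M$ is the normalized constant term. On Satake sheaves it corresponds to restriction from ${}^LG$ to ${}^LM$, compatibly with fusion [FS, VI.7.13, VI.9.6, §IX.7.1].

**Proposition 3.1.** *The complex $T_S\,\mathrm{Eis}(A)$ has a finite filtration with graded pieces $\mathrm{Eis}(T_{S_n}A)$. The filtration is natural in $A$ and $S$, and compatible with base change in $\mathcal B$.*

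*Proof.* Let $Z=\mathrm{Bun}_P\times_{\mathrm{Bun}_G,h_1}\mathrm{Hck}_G$. Let $g_1:Z\to\mathrm{Bun}_M$ be induced by $\mathrm{pr}_M$, and let $g_2:Z\to\mathrm{Bun}_G\times\mathcal B$ be induced by $h_2$. Base change and the projection formula give

$$T_S\,\mathrm{Eis}(A)=g_{2!}\big(g_1^*(\Omega\otimes A)\otimes S\big).$$

Locally on $\mathrm{Bun}_P\times\mathcal B$, the map $\mathrm{Hck}_P\to Z$ is a base change of $\mathrm{Gr}_P\to\mathrm{Gr}_G$. By [FS, VI.3.1], the latter map is a decomposition into locally closed semi-infinite strata. Their closure relations are given by sums of coroots of $U$, and $\det\mathfrak u$ pairs positively with each such coroot.

Thus, on the support of $S$, the loci $\mathrm{Hck}_P^n$ of fixed $n$ form a finite stratification of $Z$, ordered by $n$. Excision gives a filtration. Its $n$-th graded piece is given by the displayed formula with $\mathrm{Hck}_P^n$ in place of $Z$.

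On $\mathrm{Hck}_P$, the map $g_2$ factors as

$$\mathrm{Hck}_P\xrightarrow{r'}\mathrm{Hck}_M\times_{h_2,\mathrm{Bun}_M}\mathrm{Bun}_P\longrightarrow\mathrm{Bun}_P\times\mathcal B\longrightarrow\mathrm{Bun}_G\times\mathcal B,$$

and $g_1$ also factors through $r'$. By Beauville–Laszlo gluing, $r'$ is a base change of $[L^+P\backslash\mathrm{Gr}_P]\to[L^+P\backslash\mathrm{Gr}_M]$. Hence the $n$-th piece is

$$\mathrm{pr}_{G!}\,\mathrm{pr}_M^*\,h_{2!}\big(h_1^*(\Omega\otimes A)\otimes e(\mathcal D)^{-1/2}\otimes S_n\big).$$

By (3.1), this is $\mathrm{Eis}(T_{S_n}A)$. ∎

**Corollary 3.2.** *Suppose the excursion operators of $M$ act on $A$ through a parameter $\varphi$. Then those of $G$ act on $\mathrm{Eis}(A)$ through the composite of $\varphi$ with ${}^LM\to{}^LG$.*

*Proof.* An excursion operator is a composite $T_{\mathbf 1}\xrightarrow{\alpha}T_V\xrightarrow{\gamma}T_V\xrightarrow{\beta}T_{\mathbf 1}$. Here $\gamma\in W_E^J$, and $\alpha,\beta$ are maps of Satake sheaves over a diagonal geometric point.

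On $\mathrm{Eis}(A)$, all three maps respect the filtration of Proposition 3.1. For $T_{\mathbf 1}$ the filtration is concentrated at $n=0$. So the composite equals the map it induces on the graded pieces of index $0$. That map is $\mathrm{Eis}$ applied to the excursion operator of $M$ for the restricted datum. ∎

## 4. The split locus

Fix a faithful $E$-rational representation $N$ of $G$. For a rational cocharacter $\nu$, let $\|\nu\|^2$ be the sum of the squares of its weights on $N$, with multiplicity. This gives a Weyl-invariant Euclidean norm on the cocharacters of any maximal torus, and a dual norm on its characters.

Fix an $E$-rational central cocharacter $\theta$ of $M$ whose positive weight space in $\mathfrak g$ is $\mathfrak u$. A $P$-bundle is *split* if it reduces to $M$.

**Lemma 4.1.** *Let $\mathcal F$ be a $P$-bundle over a geometric point. Let $c$ be the class of its $M$-bundle and $b'$ the class of its $G$-bundle. Then $\|\nu_{b'}\|\le\|\nu_c\|$. If equality holds, then $\mathcal F$ is split, and in particular $c\mapsto b'$.*

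*Proof.* The weights of $\theta$ give a decreasing filtration $\mathrm{Fil}^\bullet$ on $\mathcal N=\mathcal F\times^PN$, with $\mathrm{gr}\,\mathcal N=\mathcal E_c\times^MN$. A subbundle of $\mathcal N$ induces a subsheaf of $\mathrm{gr}\,\mathcal N$ of the same rank and degree. So the concave Harder–Narasimhan polygon of $\mathcal N$ lies on or below that of $\mathrm{gr}\,\mathcal N$, with the same endpoints. Strict convexity of $x^2$ gives the inequality, with equality only if the polygons agree.

Suppose they agree. A vertex of a Harder–Narasimhan polygon is attained by a unique subsheaf. Hence $\mathrm{gr}(\mathcal N^{\ge a})=(\mathrm{gr}\,\mathcal N)^{\ge a}$ for every slope $a$. Therefore

$$\mathrm{Fil}^i\cap\mathcal N^{\ge a}\longrightarrow(\mathrm{gr}^i\mathcal N)^{\ge a}$$

is surjective, and its kernel has slopes $\ge a$. We have $\mathrm{Ext}^1(\mathcal O(a),\mathcal O(a'))=0$ for $a'\ge a$. So every stable summand of $\mathrm{gr}^i\mathcal N$ lifts to $\mathrm{Fil}^i$, and the filtration splits.

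The endomorphism acting by $i$ on the $i$-th summand is a section of $\mathcal F\times^P(d\theta+\mathfrak{gl}(N)_{>0})$, where the subscript refers to $\theta$-weights. Apply a $G$-equivariant projection $\mathfrak{gl}(N)\to\mathfrak g$. We obtain a section of $\mathcal F\times^P(d\theta+\mathfrak u)$. In characteristic zero, $P$ acts transitively on $d\theta+\mathfrak u$ with stabilizer $M$. So this section is a reduction to $M$. ∎

**Proposition 4.2.** *If $c\in B(M)$ maps to $b$, then $j_b^*\,\mathrm{Eis}\,j_c\simeq\mathrm{nInd}_c$.*

*Proof.* Let $\mathcal Z\subset\mathrm{Bun}_P$ be the locus with $M$-class $c$ and $G$-class $b$. We first show that every family in $\mathcal Z$ is v-locally split.

Locally its $M$-bundle is $\mathcal E_c$, so the family is given by a torsor under $\mathcal U=\mathcal E_c\times^MU$. Let $\mathcal U_i\subset\mathcal U$ be the subgroup of $\theta$-weights $\ge i$. Suppose the torsor has been reduced to $\mathcal U_i$.

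At a geometric point the $\mathcal U$-torsor is trivial, by Lemma 4.1. The map $H^0(\mathcal U)\to H^0(\mathcal U/\mathcal U_i)$ is surjective, since the exponential and the weight grading give a section. So the $\mathcal U_i$-torsor is trivial at that point too.

The v-sheaf $H^1(\mathcal U_i/\mathcal U_{i+1})$ is the Banach–Colmez space attached to the negative slope part of this vector bundle, and it is separated [FS, II.2.5]. The class of our torsor in it vanishes at all geometric points, hence vanishes. So the torsor reduces v-locally to $\mathcal U_{i+1}$, and we conclude by induction.

Thus $\mathcal Z=[*/\widetilde P_c]$, where $\widetilde P_c$ is the automorphism group of the split bundle. Write $\mathfrak u_c=\mathfrak u^+\oplus\mathfrak u^0\oplus\mathfrak u^-$ according to the signs of the slopes. Then $\widetilde P_c=\widetilde P_c^{>0}\rtimes P_c(E)$, where $\widetilde P_c^{>0}$ is built from the Banach–Colmez spaces of $\mathfrak m_c^+\oplus\mathfrak u^+$.

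Let $s_P:[*/P_c(E)]\to\mathcal Z$ and $f:\mathcal Z\to\mathrm{Bun}_G^b$ be the natural maps. As in (2.3), $s_{P!}\Lambda$ is invertible, with pullback $e_c\,e(\mathfrak u^+)$. Also $f_!s_{P!}=s_{b!}\,\mathrm{Ind}_{P_c(E)}^{G_b(E)}$. For $A\in D(\mathcal Z)$, the projection formula therefore gives

$$s_b^*f_!A=e_b\otimes\mathrm{Ind}\big(s_P^*A\otimes e_c^{-1}e(\mathfrak u^+)^{-1}\big).$$

It follows that

$$j_b^*\,\mathrm{Eis}\,j_c\tau=\mathrm{Ind}\big(\tau\otimes e_b^{1/2}\,e_c^{-1/2}\,e(\mathfrak u_c)^{1/2}\,e(\mathfrak u^+)^{-1}\big).$$

Since $\mathfrak g_b^+=\mathfrak m_c^+\oplus\mathfrak u^+\oplus(\mathfrak u^-)^\vee$, we have

$$e_b^{1/2}=e_c^{1/2}\,e(\mathfrak u^+)^{1/2}\,e(\mathfrak u^-)^{-1/2}.\tag{4.1}$$

The total twist is therefore $e(\mathfrak u^0)^{1/2}=\delta_{P_c}^{1/2}$. ∎

## 5. The non-split locus

Fix $c\in B(M)$ and $b'\in B(G)$, and put

$$\Phi=j_{b'}^*\,\mathrm{Eis}\,j_c:\ D(M_c(E),\Lambda)\to D(G_{b'}(E),\Lambda).$$

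### Frobenius

**Lemma 5.1.** *Let $k_0\subset k$ be a finite field, and let $\mathrm{Fr}$ denote the $|k_0|$-power Frobenius. Let $f:Y\to\mathrm{Spd}\,k_0$ be partially proper, representable in locally spatial diamonds, and of finite $\dim.\mathrm{trg}$. Let $C$ be a completed algebraic closure of $C_0=k_0((u^{1/p^\infty}))$. Then every class in $H^i_c(Y_C,\mathbb F_\ell)$ is fixed by a positive power of $\mathrm{Fr}_Y\times\mathrm{id}$.*

*Proof.* By base change, this group is the value at $\mathrm{Spa}\,C$ of the sheaf $R^if_!\mathbb F_\ell$. The continuous automorphisms of $C/k_0$ act on it. The sheaf becomes constant over $\mathrm{Spd}\,k$, by §2.1. So the action factors through $\mathrm{Gal}(k/k_0)$.

The restriction of the sheaf to $\mathrm{Spa}\,C_0$ is an étale sheaf. So each class has open stabilizer in the absolute Galois group of $C_0$, which surjects onto $\mathrm{Gal}(k/k_0)$. Hence each class is fixed by a positive power of $\mathrm{id}\times\mathrm{Fr}_C$.

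Finally, $\mathrm{Fr}_Y\times\mathrm{Fr}_C$ is the absolute Frobenius of $Y_C$, which acts trivially on the étale site. By partial properness, $H^i_c(Y_C,\mathbb F_\ell)$ is the colimit of the groups $H^i(Y_C,\iota_!\mathbb F_\ell)$ over the inclusions $\iota$ of quasicompact opens. So $\mathrm{Fr}_Y\times\mathrm{Fr}_C$ acts trivially on it, and the lemma follows. ∎

Choose decent representatives $b'$ and $c$, for a common integer $s\ge1$ [RZ, 1.8–1.14]. They are defined over the unramified extension of $E$ of degree $s$, and

$$t_c:=c\,\sigma(c)\cdots\sigma^{s-1}(c)=(s\nu_c)(\varpi)$$

is central in $M_c(E)$. Define the central element $t_{b'}\in G_{b'}(E)$ in the same way.

**Proposition 5.2.** *Let $\Lambda=L$ be a field of characteristic $\ell$, and let $\tau\in D(M_c(E),L)$. Every class in $H^*(\Phi(\tau))$ is fixed by a positive power of $z_\tau=t_{b'}\circ\Phi(t_c)^{-1}$.*

*Proof.* Put $k_0=\mathbb F_{q^s}$. The bundles $\mathcal E_{b'}$ and $\mathcal E_c$ are defined on the curve $X_S$ for every perfectoid space $S$ over $k_0$. Let $Y(S)$ classify $P$-bundles $\mathcal F$ on $X_S$ with isomorphisms

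$$\alpha:\mathcal F\times^PG\simeq\mathcal E_{b'},\qquad\beta:\mathcal F\times^PM\simeq\mathcal E_c .$$

Equivalently, $Y$ is the space of sections of $(\mathcal E_{b'}\times\mathcal E_c)/P$. The fibre $(G\times M)/P\simeq G/U$ is quasi-affine, so it is locally closed in a representation of $G\times M$. Hence $Y$ is locally closed in the Banach–Colmez space of a vector bundle; compare [FS, IV.4.2]. Its points over $\mathrm{Spa}(R,R^+)$ do not depend on $R^+$. So Lemma 5.1 applies to $Y$.

Write $X_S=\mathcal Y_S/\phi^{\mathbb Z}$. The map $\mathrm{Fr}_S$ induces $\phi^s$ on $\mathcal Y_S$, hence the identity on $X_S$. In any representation of $M$, the local sections of $\mathcal E_c$ are the solutions of $c\,\phi(y)=y$ on $\mathcal Y_S$. Pullback by $\mathrm{Fr}_S$ sends such a section to $\phi^s(y)=t_c^{-1}y$. The same holds for $b'$. Therefore

$$\mathrm{Fr}_Y(\mathcal F,\alpha,\beta)=(\mathcal F,\ t_{b'}^{-1}\alpha,\ t_c^{-1}\beta).$$

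By Lemma 5.1, every class in $H_c^*(Y_C,L)=H_c^*(Y_C,\mathbb F_\ell)\otimes L$ is fixed by a positive power of $(t_{b'},t_c)$.

Take $\tau_0=C_c^\infty(M_c(E),L)\otimes e_c^{1/2}$. By (2.3), $j_c\tau_0$ is the $!$-pushforward of $L$ along the point $*\to\mathrm{Bun}_M$ given by $\mathcal E_c$. By base change, $\Phi(\tau_0)$ is $R\Gamma_c(Y_C,L)$, up to a shift and a character twist. Under this identification $z_{\tau_0}$ is the action of $(t_{b'},t_c)$ multiplied by a power of $\sqrt q$. Since $\sqrt q$ is a root of unity in $L$, the assertion holds for $\tau_0$.

Consider the $L[z^{\pm1}]$-modules in which every element is fixed by a positive power of $z$. They are closed under subquotients and direct sums. They are closed under extensions because $(z^m-1)^\ell=z^{m\ell}-1$. So the objects $\tau$ satisfying the assertion are closed under shifts, cones, sums and summands. Since $\tau_0$ generates $D(M_c(E),L)$, the assertion holds for all $\tau$. ∎

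### Vanishing after a generic twist

Let $N_{\breve E}=\bigoplus_aN_a$ be the weight decomposition for $\nu_c$. Define an $E$-rational character of $M_c$ by

$$\xi=\prod_a\det(\,\cdot\mid N_a)^{sa}.$$

On a maximal torus, $\xi$ is the inner product with $s\nu_c$. Hence

$$\|\xi\|=s\|\nu_c\|,\qquad\mathrm{val}_E\,\xi(t_c)=s^2\|\nu_c\|^2.$$

For an indeterminate $x$, let $\chi$ be the unramified character $g\mapsto x^{\mathrm{val}_E\xi(g)}$ of $M_c(E)$. Let $L$ be an algebraic closure of $\overline{\mathbb F}_\ell(x)$. Choose a valuation $v$ on $L$ with $v(x)=1$. It is trivial on $\overline{\mathbb F}_\ell^\times$.

**Proposition 5.3.** *Suppose $c$ does not map to $b'$. Then $\Phi(\tau_L\otimes\chi)=0$ for every admissible complex $\tau$ over $\overline{\mathbb F}_\ell$.*

*Proof.* The functor $\Phi$ commutes with colimits, and it has finite cohomological amplitude by (E1). An admissible representation is a union of subrepresentations of finite length. So we may assume that $\tau$ is irreducible.

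Suppose some cohomology group of $\Phi(\tau_L\otimes\chi)$ is nonzero. Let $\pi$ be an irreducible subquotient of it, with central character $\omega_\pi$. There must be a $P$-bundle with classes $c$ and $b'$, so Lemma 4.1 gives

$$\|\nu_{b'}\|<\|\nu_c\|.\tag{5.1}$$

The element $t_c$ acts on $\tau_L\otimes\chi$ by a scalar of valuation $s^2\|\nu_c\|^2$. By Proposition 5.2, $\omega_\pi(t_{b'})$ differs from this scalar by a root of unity. Thus

$$v(\omega_\pi(t_{b'}))=s^2\|\nu_c\|^2.\tag{5.2}$$

We now bound the same valuation using parameters. Choose $w\in W_E$, of degree $m\neq0$, acting trivially on the dual groups of $G$, $M$, $M_c$ and $G_{b'}$. Let $\varphi$ be a parameter over $L$ for one of these groups. Conjugate the semisimple part of $\varphi(w)$ into the dual torus $X^*(T)\otimes L^\times$, and apply $v/m$. This gives a Weyl orbit $y(\varphi)$ in $X^*(T)_{\mathbb Q}$. Its norm is unchanged by Levi embeddings. It is also unchanged by the twists in (P2), which have valuation zero.

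The parameter $\varphi_\tau$ is defined over $\overline{\mathbb F}_\ell$, so $y(\varphi_\tau)=0$. By (P1), $y(\varphi_{\tau_L\otimes\chi})=\pm\xi$.

By (P2) and Corollary 3.2, the excursion operators of $G$ act on $\mathrm{Eis}\,j_c(\tau_L\otimes\chi)$ through a parameter $\varphi$ with $\|y(\varphi)\|=\|\xi\|$. They are endomorphisms of the identity functor of $D(\mathrm{Bun}_G)$. So they act by the same scalars on the restriction to the stratum $b'$, and on the subquotient $\pi$. Applying (P2) to $\pi$ gives $\|y(\varphi_\pi)\|=s\|\nu_c\|$.

Now apply (P1) to the central cocharacter $s\nu_{b'}$ of $G_{b'}$. With the Cauchy–Schwarz inequality, we get

$$|v(\omega_\pi(t_{b'}))|=|\langle y(\varphi_\pi),s\nu_{b'}\rangle|\le s^2\|\nu_c\|\,\|\nu_{b'}\|.$$

This contradicts (5.1) and (5.2). ∎

### Cancellation

Call $\Lambda$ *small* if it is Artinian and local, with residue field $\kappa$ algebraic over $\mathbb F_\ell$. Let $W$ be a discrete group. Let $K_0^W(H)$ be the Grothendieck group of the stable $\infty$-category of $W$-equivariant admissible complexes of $H$-representations over $\Lambda$. We will take $W$ to be trivial or $W_F$.

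**Theorem 5.4.** *Let $\Lambda$ be small. Let $A\in D(\mathrm{Bun}_M)$ be $W$-equivariant, ULA, and supported on finitely many strata. Then for every $b'\in B(G)$,*

$$[j_{b'}^*\,\mathrm{Eis}(A)]=\sum_{c\mapsto b'}[\mathrm{nInd}_c\,j_c^*A]\qquad\text{in }K_0^W(G_{b'}(E)).$$

*Proof.* All terms are admissible, by (E2). By excision we may assume $A=j_c\tau$ with $\tau$ admissible. If $c\mapsto b'$, apply Proposition 4.2. Otherwise we must show that $[\Phi(\tau)]=0$.

Put $R=\Lambda[x^{\pm1}]$, and regard $\chi$ as a representation on $R$. By (E2) over $R$, the $W$-equivariant complex $\Psi=\Phi(\tau\otimes_\Lambda\chi)$ is admissible over $R$. By Proposition 5.3, $\Psi\otimes_RL=0$.

Let $K$ be an open pro-$p$ subgroup of $G_{b'}(E)$. Then $\Psi^K\otimes_\Lambda\kappa$ is a perfect complex over $\kappa[x^{\pm1}]$ with torsion cohomology. So its cohomology is finite-dimensional over $\kappa$. The complex $\Psi^K$ is represented by a bounded complex of projective $\Lambda$-modules, and $\Lambda$ is Artinian and local. It follows that $\Psi^K$ is perfect over $\Lambda$.

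Thus $\Psi$ is admissible *over $\Lambda$*. The $W$-equivariant cofibre sequence

$$\Psi\xrightarrow{\,x-1\,}\Psi\longrightarrow\Phi(\tau)$$

now gives $[\Phi(\tau)]=[\Psi]-[\Psi]=0$. ∎

## 6. Proof of Theorem B

### Small coefficient rings

Let $\Lambda$ be small, and let $\tau$ be any admissible complex. We prove (B) in $K_0^{W_F}(G_{b'}(E))$. Let $S$ be the Satake sheaf of $V$ over $\mathrm{Div}^1_F$, and put

$$Q=j_{b'}^*\,T_S\,\mathrm{Eis}(j_c\tau).$$

By Lemma 4.1, $\mathrm{Eis}(j_c\tau)$ is supported on classes $b''$ with $\|\nu_{b''}\|\le\|\nu_c\|$. There are finitely many such classes, since their slopes on $N$ have bounded denominators and the Newton map has finite fibres. Excision and Theorem 5.4, with $W$ trivial, give

$$[Q]=\sum_{b''}\big[\mathcal H^{G,V}_{b'',b'}\big(j_{b''}^*\mathrm{Eis}(j_c\tau)\big)\big]=\big[\mathcal H^{G,V}_{b,b'}(\mathrm{nInd}_c\,\tau)\big].$$

On the other hand, the filtration of Proposition 3.1 is defined over $\mathrm{Div}^1_F$, so it is $W_F$-equivariant. The complex $T_{S_M}j_c\tau$ is ULA and supported on finitely many strata. Theorem 5.4, with $W=W_F$, gives

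$$[Q]=\big[j_{b'}^*\,\mathrm{Eis}(T_{S_M}j_c\tau)\big]=\sum_{c'\mapsto b'}\big[\mathrm{nInd}_{c'}\,\mathcal H^{M,V|_{\widehat M}}_{c,c'}(\tau)\big].$$

This proves (B) for small $\Lambda$, and in particular for $\overline{\mathbb F}_\ell$.

### Characteristic zero

We use the following result of Dat. It combines the Langlands classification for the $\ell$-adic valuation with the integrality of $\ell$-adically tempered representations [Dat, §§3 and 6].

- **(D)** Let $H/E$ be reductive. The Grothendieck group of finite length smooth $\overline{\mathbb Q}_\ell$-representations of $H(E)$ is generated by parabolic inductions of representations $\tau_0\otimes\psi$ of Levi subgroups. Here $\psi$ is an unramified character. The representation $\tau_0$ is irreducible and has an admissible invariant lattice over the ring of integers of a finite extension of $\mathbb Q_\ell$.

**Lemma 6.1.** *Suppose we are given an element $\Theta_R(\tau)\in R$ for every $\mathbb Z_\ell[\sqrt q]$-algebra $R$ and every admissible complex $\tau$ of $H(E)$-representations over $R$. Suppose $\Theta$ is additive, commutes with extension of scalars, and vanishes for small $R$. Then $\Theta$ vanishes on all finite length $\overline{\mathbb Q}_\ell$-representations.*

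*Proof.* Let $\tau$ be an admissible lattice over the ring of integers $\mathcal O$ of a finite extension of $\mathbb Q_\ell(\sqrt q)$. Then $\Theta_{\mathcal O}(\tau)$ vanishes modulo every power of $\ell$, so it is zero.

Now fix $\tau_0$ as in (D). Apply $\Theta$ to the induction of $\tau_0$ twisted by the universal unramified character. This shows that $\psi\mapsto\Theta(\mathrm{Ind}(\tau_0\otimes\psi))$ is a regular function on the torus of unramified characters. It vanishes at all $\overline{\mathbb Z}_\ell^\times$-valued characters, by the first paragraph. These are Zariski dense, so the function is zero. Conclude by (D). ∎

The functors in (B) are defined over every $\mathbb Z_\ell[\sqrt q]$-algebra, using $D_{\mathrm{lis}}$. They preserve admissibility, commute with extension of scalars, and agree with the functors above for torsion rings [FS, VII.5.2, VII.6.6, §VII.7, §IX.2].

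Fix an open pro-$p$ subgroup $K\subset G_{b'}(E)$, a double coset operator $[KgK]$, and $w\in W_F$. Let $\Theta_R(\tau)$ be the difference of the traces of $[KgK]\,w$ on the $K$-invariants of the two sides of (B). Such a trace is additive in equivariant cofibre sequences, so it factors through $K_0^{W_F}$. Hence $\Theta$ vanishes for small rings.

By Lemma 6.1, all these traces agree over $\overline{\mathbb Q}_\ell$. Linear independence of characters proves Theorem B. ∎

## 7. Proof of Theorem A

**Step 1: the cohomology as a Hecke operator.** For open pro-$p$ subgroups $K\subset G(E)$, put

$$\Gamma_K=R\Gamma_c(\mathrm{Sht}_{G,b,\mu,K,\mathbb C_p},\mathbb Z_\ell).$$

This is a compact object of $D(G_b(E),\mathbb Z_\ell)$ [FS, §IX.3]. Let $\tau$ be an admissible complex over any $\mathbb Z_\ell[\sqrt q]$-algebra. The perfect complexes

$$\mathcal C_{G,\mu}(\tau)^K=\Gamma_K\otimes_{G_b(E)}\tau$$

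are the invariants of a $W_F$-equivariant admissible complex $\mathcal C_{G,\mu}(\tau)$. Its formation commutes with extension of scalars. Tensor–Hom adjunction gives

$$\mathrm{Mant}_{G,b,\mu}(\rho)=[\mathcal C_{G,\mu}(\rho^\vee)^\vee](-d_\mu),\tag{7.1}$$

where $\vee$ denotes the smooth dual. By compactness, only finitely many Bernstein components contribute at each level. So we may assume that $\rho$ has finite length.

The Satake sheaf of $\mu$ is $S_\mu=\Lambda\langle d_\mu/2\rangle$ on $\mathrm{Gr}_{G,\mu}$. The tower is the fibre of the Hecke correspondence of type $\mu$ over $\mathcal E_b$ and the trivial bundle. For torsion coefficients, base change therefore identifies $\mathcal C_{G,\mu}(\tau)$ with $i_1^*T_{S_\mu}i_{b!}s_{b!}\tau\,\langle-d_\mu/2\rangle$; compare [FS, §IX.3] and [HKW, §6.4]. By (2.3),

$$\mathcal C_{G,\mu}(\tau)=j_1^*\,T_{S_\mu}\,j_b(\tau\otimes e_b^{1/2})\,\langle-d_\mu/2\rangle.\tag{7.2}$$

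**Step 2: the constant term of $S_\mu$.** The $P$-orbits on the flag variety $\mathrm{Gr}_{G,\mu}$ are indexed by the $M$-classes $\lambda$ in $\mu$. Let $a_\pm$ be the multiplicity of the weight $\pm1$ of $\lambda$ on $\mathfrak u$. The orbit of $\lambda$ is a fibration over $\mathrm{Gr}_{M,\lambda}$ in affine spaces of dimension $a_+=a(\lambda)$. Moreover,

$$n=a_+-a_-,\qquad d_\mu=d_\lambda+a_++a_-.\tag{7.3}$$

So the restriction of $(S_\mu)_M$ to $\mathrm{Gr}_{M,\lambda}$ is $\Lambda\langle d_\mu/2-a_++n/2\rangle=\Lambda\langle d_\lambda/2\rangle$. Thus $(S_\mu)_M=\bigoplus_\lambda S_\lambda$. Over $\mathrm{Div}^1_F$, the $W_F$-orbit of $\lambda$ contributes the Hecke operator $\mathrm{Ind}_{W_{F_\lambda}}^{W_F}T_{S_\lambda}$.

**Step 3: small coefficients.** Let $\Lambda$ be small, and let $c=[b]_M$. Apply (B) with $b'=1$ to $\tau\otimes e_b^{1/2}$. A class $c'\mapsto1$ has trivial Newton point, so it lies in the kernel of $H^1(E,M)\to H^1(E,G)$. That kernel is trivial, so only $c'=1$ occurs.

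Since $M_b=G_b$, we have $\mathfrak u^0=0$. So (4.1) reads

$$e_b^{1/2}=e_c^{1/2}\,e(\mathfrak u_c)^{1/2}\,e(\mathfrak u^-)^{-1}.$$

The complex $e(\mathfrak u^-)$ is $\varepsilon$ placed in an even degree. Hence, up to an even shift,

$$j_c(\tau\otimes e_b^{1/2})=\Omega\otimes j_c(\tau\varepsilon^{-1}\otimes e_c^{1/2}).$$

By (3.1), $T_{S_\lambda}(\Omega\otimes A)=\Omega\otimes T_{S_\lambda}A\,\langle n/2\rangle$. The stalk of $\Omega$ at the trivial bundle is $\delta_P^{1/2}$. Using (7.2) for $M$, we get

$$\big[j_1^*T_{S_\lambda}j_c(\tau\otimes e_b^{1/2})\big]=\big[\delta_P^{1/2}\otimes\mathcal C_{M,\lambda}(\tau\varepsilon^{-1})\,\langle(d_\lambda+n)/2\rangle\big].$$

This is zero unless $\lambda\in I$, since otherwise the tower for $(M,b,\lambda)$ is empty. By (7.3), $(d_\lambda+n-d_\mu)/2=-a_-$. Therefore (B) becomes

$$[\mathcal C_{G,\mu}(\tau)]=\sum_{\lambda\in I/W_F}\Big[\mathrm{Ind}_{W_{F_\lambda}}^{W_F}\mathrm{Ind}_{P(E)}^{G(E)}\big(\delta_P\otimes\mathcal C_{M,\lambda}(\tau\varepsilon^{-1})\big)(-a_-)\Big].\tag{7.4}$$

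**Step 4: conclusion.** Apply Lemma 6.1 to the differences of traces on the two sides of (7.4), as in §6. This shows that (7.4) holds for finite length $\tau$ over $\overline{\mathbb Q}_\ell$.

Take $\tau=\rho^\vee$ and pass to smooth duals. The dual of $\mathrm{Ind}(\delta_P\otimes\pi)$ is $\mathrm{Ind}(\pi^\vee)$. By (7.1),

$$\mathrm{Mant}_{G,b,\mu}(\rho)=\sum_{\lambda\in I/W_F}\mathrm{Ind}_{W_{F_\lambda}}^{W_F}\mathrm{Ind}_{P(E)}^{G(E)}\,\mathrm{Mant}_{M,b,\lambda}(\rho\otimes\varepsilon)\,(d_\lambda+a_--d_\mu).$$

By (7.3), the last twist is $(-a(\lambda))$. This proves Theorem A. ∎
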